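\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\parnum}{\par\medskip\noindent\refstepcounter{subsubsection}\textbf{(\thesubsubsection)}\ }
\newenvironment{thm}{\parnum\textbf{Theorem.}\itshape}{\par\medskip}
\newenvironment{prop}{\parnum\textbf{Proposition.}\itshape}{\par\medskip}
\newenvironment{lm}{\parnum\textbf{Lemma.}\itshape}{\par\medskip}
\newenvironment{cor}{\parnum\textbf{Corollary.}\itshape}{\par\medskip}
\newenvironment{rmk}{\parnum\textit{Remark.}}{\par\medskip}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Rcal}{\mathcal R}
\DeclareMathOperator{\Pic}{Pic}
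\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}
\title[The Hodge line bundle on moduli of surfaces]{Ampleness of the Hodge line bundle on moduli of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the determinant of the Hodge bundle is ample on the Gieseker moduli space of complex surfaces of general type, with no hypothesis on the period map. The proof combines a relation in the rational Picard group with a relative Bogomolov inequality over singular bases. It follows that every moduli space of surfaces of general type with $p_g=0$ is quasi-affine.
\end{abstract}
\maketitle

\section*{Introduction}

The determinants $\lambda_\nu=\det f_*\omega_f^{\nu}$, where $f$ is the universal family, are the basic line bundles on a moduli space of varieties of general type. On the moduli space of smooth curves of genus $g\geq 2$ all of them are ample. For the Hodge line bundle $\lambda_1$ this can be deduced from the Torelli theorem and \cite{BB}. It is also a consequence of Mumford's relation $\lambda_\nu=(6\nu^2-6\nu+1)\lambda_1$, see \cite{Mum}.

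Let now $M$ be the moduli space of canonical models of complex surfaces of general type with given $K^2$. Gieseker proved that $M$ is quasi-projective \cite{Gie}, and Viehweg that $\lambda_\nu$ is ample on $M$ for $\nu\geq 2$ \cite{Vie}. On the compactification by stable surfaces, ampleness is known for $\lambda_\nu$ with $\nu$ sufficiently divisible \cite{Kol90} and for the CM line bundle \cite{PX}.

These theorems leave out $\lambda_1$. Hodge theory produces an ample line bundle when the period map is quasi-finite \cite{BBT}, but period maps of surfaces can have fibres of positive dimension \cite{Cat,Tod}. The extreme case is that of surfaces with $p_g=0$. There the period map is constant and $\lambda_1$ is trivial, so that to ask whether $\lambda_1$ is ample is to ask whether the moduli space is quasi-affine. For Enriques surfaces the answer is yes, by a theorem of Borcherds \cite{Bor}. Surfaces of general type with $p_g=0$ have not been classified (see \cite{BCP}), and to our knowledge the answer was available only for families given by an explicit construction.

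We settle the question for all surfaces of general type.

\begin{mainthm}
The Hodge line bundle $\lambda_1$ is ample on $M$.
\end{mainthm}

Note that $M$ includes the canonical models with rational double points, and that it need not be normal or reduced. The theorem, in the more precise form (\ref{thm:main}), has the following consequences.

\begin{maincor}
Over the complex numbers:
\begin{enumerate}
\item The moduli space of surfaces of general type with $p_g=0$ is quasi-affine.
\item If a smooth family of minimal surfaces of general type over a smooth variety $B$ is projective, has constant periods and has a quasi-finite moduli map, then $B$ is quasi-affine.
\item A family of canonical models $f:X\to B$ over a smooth projective curve satisfies
\[ K_{X/B}^3\leq 96\,(\deg f_*\omega_{X/B}-\deg R^1f_*\omega_{X/B}). \]
\end{enumerate}
\end{maincor}

For surfaces there is no universal proportionality between the $\lambda_\nu$, as Riemann--Roch expresses them in terms of two classes. Our substitute for Mumford's relation is the fact that one combination of these two classes is a direct image of the discriminant $4c_2-c_1^2$ of the relative cotangent sheaf, multiplied by the canonical class. This direct image is a limit of ample classes, because the cotangent sheaf of each fibre is semistable.

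The use of Riemann--Roch to prove that a moduli space is quasi-affine comes from the proof of Borcherds' theorem given by Pappas \cite{Pap}. The argument with symmetric powers goes back to Bogomolov \cite{Bog}. Its relative version is due to Moriwaki \cite{Mor}, who proved the weak positivity of the discriminant for families of curves over a smooth base. Part (3) of the Corollary can be deduced directly from his theorem and Riemann--Roch, and is a relative analogue of an inequality of Miyaoka \cite{Miy}. Smooth bases do not suffice for the Theorem, since ampleness on a non-proper scheme cannot be tested on a resolution, or even on the normalization. We therefore adapt Moriwaki's argument so that it produces sections over an arbitrary quasi-projective base.

The method is limited to dimension two, where the discriminant is related to the Hodge bundle, and to characteristic zero, where the required semistability holds.

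\subsection*{Structure of the paper}
In Section \ref{sec:relations} we introduce the line bundles attached to a family of canonical surfaces and find the relations between them (Proposition \ref{prop:relations}).

In Section \ref{sec:discriminant} we prove the positivity of the discriminant (Theorem \ref{thm:discriminant}). The sections are constructed in Lemma \ref{lm:section}.

In Section \ref{sec:moduli} we apply these results to a finite flat cover of the moduli stack. This gives Theorem \ref{thm:main} and Corollaries \ref{cor:pg0}, \ref{cor:periods} and \ref{cor:slope}.

\section{Relations in the Picard group of a family of canonical surfaces}\label{sec:relations}

This section fixes the notation and contains the Riemann--Roch computation. The classes $\lambda_\nu$ and $\mu$ are defined in (\ref{par:families}), and Proposition \ref{prop:relations} compares them with the discriminant of the cotangent sheaf. All schemes are of finite type over $\CC$.

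\subsection{Families of canonical surfaces}\leavevmode

\parnum\label{par:positivity}
Let $S$ be a quasi-projective scheme and let $\xi\in\Pic(S)_\QQ$. We say that $\xi$ is \emph{free} at a closed point $s$ if a positive multiple of $\xi$ is represented by a line bundle having a global section that does not vanish at $s$. We say that $\xi$ is \emph{semiample} if it is free at every closed point. By quasi-compactness, a multiple of $\xi$ is then represented by a globally generated line bundle.

Ampleness is meant in the sense of \cite[4.5]{EGA}, and we use the following standard facts. The sum of an ample class and a semiample class is ample. If $\xi$ is ample and $\tau$ is arbitrary, then $\xi+t\tau$ is ample for all small rational $t$. Ampleness can be checked on $S_{\rm red}$, and is preserved by pullback along separated quasi-finite morphisms. Finally, $S$ is quasi-affine if and only if $\Ocal_S$ is ample.

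\parnum\label{par:families}
A \emph{canonical surface} is an integral normal projective surface with at most rational double points and ample canonical bundle. A \emph{family of canonical surfaces} is a flat projective morphism $f:X\to S$ whose geometric fibres are canonical surfaces. We write $\omega$ for its relative dualizing sheaf, which is invertible.

Rational double points are Du Bois, so the sheaves $R^if_*\Ocal_X$ are locally free and commute with base change \cite[Th.~2.62]{Kol23}. By duality the same holds for $R^if_*\omega\simeq (R^{2-i}f_*\Ocal_X)^\vee$. For $\nu\geq 2$, the higher cohomology of $\omega^\nu$ on the fibres is zero by Kawamata--Viehweg vanishing. Hence the classes
\[ \lambda_\nu:=\det f_*\omega^\nu\quad(\nu\geq1),\qquad \alpha:=\det R^1f_*\omega,\qquad \mu:=\det Rf_*\omega=\lambda_1-\alpha \]
are defined in $\Pic(S)$ and commute with base change. For $\nu\geq2$ we have $\lambda_\nu=\det Rf_*\omega^\nu$.

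\begin{lm}\label{lm:alpha}
If $S$ is reduced and quasi-projective, then $\alpha$ is semiample.
\end{lm}
\begin{proof}
We may assume that $S$ is connected. The fibres of $f$ are normal and their irregularity $q$ is constant. Thus $\Pic^0_{X/S}$ is an abelian scheme \cite[Pr.~9.5.20]{Kle}. It is projective over $S$, and its Lie algebra is $R^1f_*\Ocal_X$ \cite[8.2, 8.4]{BLR}. A relatively ample line bundle gives a morphism from $S$ to a moduli stack of polarized abelian varieties of dimension $q$. The class $\alpha$ is the pullback of the determinant of the Hodge bundle of that stack, which is ample on the coarse space by \cite{BB}.
\end{proof}

\subsection{The relations}\leavevmode

\parnum\label{par:GRR}
We need identities in the Picard group of a singular scheme, so we use Riemann--Roch in the form of \cite[Exp.~VIII, Th.~3.6]{SGA}; see also \cite[Ch.~V]{FL}. For a quasi-projective scheme $Y$, let $\Gr^\bullet(Y)$ be the graded ring of the $\gamma$-filtration on the Grothendieck ring of vector bundles, tensored with $\QQ$. The determinant identifies $\Gr^1(Y)$ with $\Pic(Y)_\QQ$ \cite[Exp.~X, 5.3]{SGA}.

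A projective local complete intersection morphism $p:Y\to S$ of relative dimension $d$ has a pushforward $p_*:\Gr^i(Y)\to\Gr^{i-d}(S)$. This pushforward is functorial and satisfies the projection formula. For the inclusion of an effective Cartier divisor $D$, it sends $1$ to $c_1(\Ocal(D))$. For every perfect complex $F$ on $Y$ we have
\begin{equation}\label{eq:GRR}
\det Rp_*F=p_*\{\ch(F)\td(T_p)\}_{d+1}\quad\text{in }\Pic(S)_\QQ,
\end{equation}
where $T_p$ is the virtual relative tangent bundle and $\{\ \}_i$ denotes the part of degree $i$.

\parnum\label{par:cotangent}
Let $f:X\to S$ be a family of canonical surfaces, with $S$ quasi-projective, and set $\Omega:=\Omega^1_{X/S}$. Rational double points are hypersurface singularities, so $f$ is a local complete intersection morphism. An embedding of $X$ in a projective space over $S$ gives the conormal sequence
\begin{equation}\label{eq:conormal}
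0\longrightarrow\Rcal\longrightarrow\Pcal\longrightarrow\Omega\longrightarrow0,
\end{equation}
where $\Rcal$ and $\Pcal$ are locally free. The first map is injective because it is injective on every fibre. The class $[\Omega]=[\Pcal]-[\Rcal]$ has rank two and determinant $\omega$, and its dual is $T_f$. We put
\[ k:=c_1(\omega),\qquad c:=c_2([\Omega]),\qquad \delta:=4c-k^2, \]
and we define two elements of $\Pic(S)_\QQ$ by
\[ \kappa:=f_*(k^3),\qquad \beta:=f_*(\delta k). \]

\begin{prop}\label{prop:relations}
Set $a_\nu:=\nu(\nu-1)(2\nu-1)/12$. For $\nu\geq2$ we have
\[ \lambda_\nu=a_\nu\kappa+(2\nu-1)\mu,\qquad \beta=96\mu-\kappa. \]
In particular $\beta=2(51\mu-\lambda_2)$, and
\begin{equation}\label{eq:key}
(96a_\nu+2\nu-1)\,\mu=\lambda_\nu+a_\nu\beta.
\end{equation}
\end{prop}
\begin{proof}
Up to degree three,
\[ \td(T_f)=1-\frac k2+\frac{k^2+c}{12}-\frac{kc}{24}. \]
So (\ref{eq:GRR}) gives, for every $\nu$,
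\[ \det Rf_*\omega^\nu=\Big(\frac{\nu^3}6-\frac{\nu^2}4+\frac\nu{12}\Big)\kappa+\frac{2\nu-1}{24}f_*(kc). \]
The coefficient of $\kappa$ is $a_\nu$. Taking $\nu=1$ we find $f_*(kc)=24\mu$, and the stated formulas follow.
\end{proof}

\begin{rmk}
When $f$ has singular fibres, the class $c_3([\Omega])$ need not vanish. However, it does not occur in the degree three part of the Todd class. This is why the rational double points contribute no correction term to Proposition \ref{prop:relations}.
\end{rmk}

\section{Positivity of the discriminant of the relative cotangent sheaf}\label{sec:discriminant}

Throughout this section $f:X\to S$ is a family of canonical surfaces over a connected quasi-projective scheme. We cut $X$ down to a flat family of curves, and in Lemma \ref{lm:det} we compute the determinant of the cohomology of the symmetric powers of $\Omega$ on it. Lemma \ref{lm:section} gives sections of a twist of the inverse of this determinant. Theorem \ref{thm:discriminant} follows by comparing the orders of growth.

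\subsection{Symmetric powers on a family of curves}\leavevmode

\begin{lm}\label{lm:cut}
Let $Y\subset\PP^n$ be a locally closed subscheme. Let $Y\to S$ be a flat projective morphism whose fibres are Cohen--Macaulay of pure dimension $d\geq1$. If $m>\dim S$, a general form of degree $m$ cuts out a relative effective Cartier divisor on $Y$. Its fibres are Cohen--Macaulay of pure dimension $d-1$.
\end{lm}
\begin{proof}
Let $V$ be the space of forms of degree $m$. Consider the closed set $I\subset S\times V$ of the pairs $(t,\sigma)$ such that $\sigma$ vanishes on an irreducible component of $Y_t$. Any $m+1$ distinct points impose independent conditions on $V$. So each fibre of $I\to S$ is a finite union of linear subspaces of codimension at least $m+1$, and $\dim I<\dim V$.

A general $\sigma$ therefore vanishes on no component of any fibre. As the fibres are Cohen--Macaulay, it is a nonzerodivisor on all of them.
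\end{proof}

\parnum\label{par:FN}
Let $D\subset X$ be a nonempty relative effective Cartier divisor, and let $g:D\to S$ be the projection. The fibres of $g$ are Cohen--Macaulay curves. They may be non-reduced, and they may pass through singular points of the fibres of $f$. For $N\geq1$ we define sheaves on $D$ by
\[ F_N:=(\Sym^{2N}\Omega\otimes\omega^{-N-1})|_D,\qquad P_N:=(\Sym^{2N}\Pcal\otimes\omega^{-N-1})|_D. \]
Thus $P_N$ is locally free and $F_N$ is a quotient of it. We also set
\[ u_N:=\frac{N(N+1)(2N+1)}6,\qquad \tau:=\det Rg_*(\omega^{-1}|_D). \]

\begin{lm}\label{lm:det}
The sheaf $F_N$ is flat over $S$ and has a finite locally free resolution. In $\Pic(S)_\QQ$ we have
\[ \det Rg_*F_N=-u_N\,f_*\big(\delta\cdot c_1(\Ocal_X(D))\big)+(2N+1)\tau. \]
\end{lm}
\begin{proof}
Restrict $\Rcal\to\Pcal$ to $D$. For $n\geq1$ let $K_n$ be the Koszul complex with terms $\bigwedge^i\Rcal\otimes\Sym^{n-i}\Pcal$. Its homology in degree zero is $\Sym^n\Omega|_D$.

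The fibres of $f$ have embedding dimension at most three. So, locally on $D$, the map $\Rcal\to\Pcal$ is the direct sum of an isomorphism and of a map $v:\Ocal_D\to\Ocal_D^3$. The vector $v$ vanishes only where $f$ is not smooth. The complex $K_n$ is then locally quasi-isomorphic to
\begin{equation}\label{eq:local}
\Sym^{n-1}\Ocal_D^3\xrightarrow{\ \cdot v\ }\Sym^n\Ocal_D^3 .
\end{equation}
On a fibre $D_t$ this map is injective away from finitely many points. Since $D_t$ is a Cohen--Macaulay curve, it is injective on all of $D_t$. By the local criterion of flatness, (\ref{eq:local}) is injective and its cokernel is flat over $S$. Hence $K_n$ is a resolution of $\Sym^n\Omega|_D$, and the first assertion is proved.

By the splitting principle applied to $\Rcal$ and $\Pcal$,
\[ 1+\sum_{n\geq1}\ch(K_n)z^n=\exp\Big(\sum_{j\geq1}\frac{z^j}j\sum_{i\geq0}j^i\ch_i([\Omega]|_D)\Big). \]
As $[\Omega]$ has rank two, the part of $\ch(K_n)$ of degree at most two is a universal polynomial in $k$ and $c$. It can be computed on a vector bundle of rank two, with Chern roots $x,y$. For such a bundle $E$, the roots of $\Sym^{2N}E\otimes(\det E)^{-N}$ are $j(x-y)$ for $-N\leq j\leq N$, and $(x-y)^2=c_1^2-4c_2$. Therefore, up to degree two,
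\[ \ch(F_N)=(2N+1-u_N\delta|_D)\ch(\omega^{-1}|_D). \]
Now (\ref{eq:GRR}) for $g$ gives $\det Rg_*F_N=(2N+1)\tau-u_Ng_*(\delta|_D)$. We conclude by the projection formula for $D\subset X$.
\end{proof}

\subsection{Construction of sections}\leavevmode

\begin{lm}\label{lm:section}
Let $s\in S$ be a closed point. Assume that $C:=D_s$ is a smooth connected curve contained in the smooth locus of $X_s$, and that $\Omega|_C$ is semistable. Let $H$ be an ample line bundle on $S$. Then there is an integer $b$ such that, for every $N\geq1$, the line bundle
\[ (\det Rg_*F_N)^{-1}\otimes H^{b(N+1)(2N+1)} \]
has a global section that does not vanish at $s$.
\end{lm}
\begin{proof}
We use the same letter for $H$ and its pullbacks, and we fix a trivialization of $H$ at $s$. Let $\gamma$ be the genus of $C$, and let $w:=\deg\omega|_C>0$. By Lemma \ref{lm:cut} there is a relative effective Cartier divisor $Z\subset D$ with
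\[ \deg Z_s>w+2\gamma-2. \]
It is finite over $S$, and it does not depend on $N$.

\emph{Step 1: cohomology on $C$.} In characteristic zero, the symmetric powers of a semistable bundle on a curve are semistable \cite[Sec.~3.2]{HL}. So $F_N|_C$ is semistable, of rank $2N+1$ and slope $-w$. It follows that
\[ H^0(C,F_N|_C)=0,\qquad H^1(C,F_N(Z)|_C)=0, \]
and that $H^1(C,F_N|_C)$ has dimension
\[ r:=(2N+1)(w+\gamma-1). \]
Since $Z_s$ is finite, and by the second vanishing, both maps in
\begin{equation}\label{eq:surj}
H^0(Z_s,P_N(Z)|_{Z_s})\longrightarrow H^0(Z_s,F_N(Z)|_{Z_s})\longrightarrow H^1(C,F_N|_C)
\end{equation}
are surjective.

\emph{Step 2: lifting a basis.} Since $Z\to S$ is finite, $H$ is ample on $Z$. For an integer $a$, put
\[ G:=(\Sym^2\Pcal\otimes\omega^{-1}\otimes H^a)|_Z,\qquad L:=(\omega^{-1}|_D\otimes\Ocal_D(Z)\otimes H^a)|_Z. \]
Choose $a$ so that $G$ is globally generated on $Z$ and $g_*L$ is globally generated on $S$. This choice is independent of $N$.

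Finite pushforward commutes with base change, so $H^0(Z,L)\to H^0(Z_s,L|_{Z_s})$ is surjective. Set $H_N:=H^{a(N+1)}$. The sheaf $(P_N(Z)\otimes H_N)|_Z$ is a quotient of $G^{\otimes N}\otimes L$, and hence of a direct sum of copies of $L$. Therefore the restriction
\begin{equation}\label{eq:lift}
H^0\big(Z,(P_N(Z)\otimes H_N)|_Z\big)\longrightarrow H^0(Z_s,P_N(Z)|_{Z_s})
\end{equation}
is surjective too.

The sequence $0\to P_N\to P_N(Z)\to P_N(Z)|_Z\to0$ is exact on $D$ and remains exact on $C$. Its connecting homomorphism, followed by the map induced by $P_N\to F_N$, gives
\[ H^0\big(Z,(P_N(Z)\otimes H_N)|_Z\big)\longrightarrow H^1(D,F_N\otimes H_N). \]
Composing with the restriction to $C$ we obtain, by naturality, the composition of (\ref{eq:lift}) and (\ref{eq:surj}). Consequently there are classes
\[ e_1,\dots,e_r\in H^1(D,F_N\otimes H_N) \]
that restrict to a basis of $H^1(C,F_N|_C)$.

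\emph{Step 3: the determinant.} By Lemma \ref{lm:det}, the sheaf $F_N$ is flat over $S$. So $E:=Rg_*(F_N\otimes H_N)$ is a perfect complex of tor-amplitude $[0,1]$, and it commutes with derived base change. Its rank is $-r$, because $S$ is connected.

The classes $e_i$ define a morphism $\Ocal_S^r[-1]\to E$. Its cone $Q$ sits in a triangle $E\to Q\to\Ocal_S^r\to E[1]$. Thus $Q$ has tor-amplitude $[0,1]$ and rank zero. As $S$ is quasi-projective, $Q$ is represented by a map $\partial:Q^0\to Q^1$ between vector bundles of the same rank.

By Step 1 and the choice of the $e_i$, the map $\partial$ is an isomorphism at $s$. Hence $\det\partial$ is a global section of
\[ (\det Q)^{-1}\simeq(\det E)^{-1}\simeq(\det Rg_*F_N)^{-1}\otimes H_N^{\,r} \]
that does not vanish at $s$. We can take $b=a(w+\gamma-1)$.
\end{proof}

\parnum\label{par:semistable}
The hypothesis of Lemma \ref{lm:section} will be verified by means of two known results.
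\begin{itemize}
\item If $Y$ is a canonical surface, then $(\Omega^1_Y)^{\vee\vee}$ is slope semistable with respect to $K_Y$. This is due to Enoki \cite{Eno}; see also \cite[Th.~A]{Gue}.
\item Let $Y$ be a normal complex projective surface, and let $F$ be a torsion free sheaf, slope semistable with respect to a very ample $\Ocal_Y(1)$. For all large $m$, the restriction of $F$ to a general member of $|\Ocal_Y(m)|$ is semistable. This is due to Flenner \cite{Fle}; see also \cite[Th.~7.1.1]{HL}.
\end{itemize}

\begin{thm}\label{thm:discriminant}
Let $A\in\Pic(X)_\QQ$ be an ample class whose restriction to each fibre is a positive multiple of the canonical class. Then $f_*(\delta A)+H$ is semiample for every ample class $H\in\Pic(S)_\QQ$.
\end{thm}
\begin{proof}
After multiplying $A$ and $H$ by the same positive integer, we may assume that $H$ is a line bundle and that $A=\Ocal(1)|_X$ for a locally closed embedding $X\subset\PP^n$. Fix a closed point $s\in S$.

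For large $m$, the forms of degree $m$ cut out the complete linear system $|\Ocal_{X_s}(m)|$. Let $D\subset X$ be the zero scheme of a general such form. It is a relative effective Cartier divisor by Lemma \ref{lm:cut}. By Bertini's theorem, $D_s$ is smooth and connected and avoids the singular points of $X_s$. By (\ref{par:semistable}), $\Omega|_{D_s}$ is semistable.

Lemmas \ref{lm:det} and \ref{lm:section} now show that
\[ mu_N\,f_*(\delta A)-(2N+1)\tau+b(N+1)(2N+1)H \]
is free at $s$ for all $N\geq1$. Here $m$, $b$ and $\tau$ do not depend on $N$. Dividing by $mu_N$, we see that $f_*(\delta A)+\rho_N$ is free at $s$, where
\[ \rho_N:=\frac{6b}{mN}\,H-\frac6{mN(N+1)}\,\tau. \]
For $N$ large, $H-\rho_N$ is ample, and in particular free at $s$. So the sum $f_*(\delta A)+H$ is free at $s$.
\end{proof}

\section{The Hodge line bundle on moduli of surfaces of general type}\label{sec:moduli}

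We now turn to the moduli space. In (\ref{par:cover}) we choose a finite flat cover of the moduli stack to which Section \ref{sec:discriminant} applies. The main result is Theorem \ref{thm:main}, and its consequences are collected in the last subsection.

\subsection{A cover of the moduli stack}\leavevmode

\parnum\label{par:KSBA}
Fix the value of $K^2$. Let $\Mcal$ be the stack of canonical surfaces with this invariant, and let $M$ be its coarse space. A power of any line bundle on $\Mcal$ descends to $M$, with the same global sections. So the classes of (\ref{par:families}) define elements of $\Pic(M)_\QQ=\Pic(\Mcal)_\QQ$.

The stack $\Mcal$ is open in the stack $\overline\Mcal$ of stable surfaces with the same $K^2$. Let $\bar f$ be the universal family over $\overline\Mcal$. We use the following facts \cite{Kol90,Ale,Fuj,Kol23}.
\begin{itemize}
\item $\overline\Mcal$ is a proper Deligne--Mumford stack, with projective coarse space $\overline M$.
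\item For $\nu$ sufficiently large and divisible, the reflexive power $\omega_{\bar f}^{[\nu]}$ is a relatively very ample line bundle. Its direct image is a nef vector bundle that commutes with base change, and the determinant of this bundle is ample on $\overline M$.
\end{itemize}
We fix such an integer $\nu\geq2$, and we denote this determinant by $H$. The restriction of $H$ to $\Mcal$ is $\lambda_\nu$.

\parnum\label{par:cover}
The frame bundle of $\bar f_*\omega_{\bar f}^{[\nu]}$ has trivial stabilizers, so $\overline\Mcal$ is a quotient stack. Kresch and Vistoli \cite{KV} proved that a separated Deligne--Mumford quotient stack of finite type over a field, with quasi-projective coarse space, has a finite flat surjective cover by a scheme. Let $\overline S\to\overline\Mcal$ be such a cover. The scheme $\overline S$ is finite over $\overline M$, so it is projective and $H$ is ample on it.

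We write $\pi:S\to\Mcal$ for the restriction of the cover. We write $\overline X\to\overline S$ and $f:X\to S$ for the induced families.

\begin{lm}\label{lm:total}
For every rational $\epsilon>0$, the class $k+\epsilon f^*H$ is ample on $X$.
\end{lm}
\begin{proof}
On the projective scheme $\overline X$, the line bundle $\omega^{[\nu]}$ is a quotient of the pullback of a nef vector bundle, so it is nef. It is also relatively ample, so $\omega^{[\nu]}+tH$ is ample for large $t$. The sum of a nef class and an ample class is ample. Hence $\omega^{[\nu]}+tH$ is ample for every $t>0$, and we restrict it to $X$.
\end{proof}

\begin{lm}\label{lm:descent}
Let $\xi\in\Pic(\Mcal)_\QQ$. If $\pi^*\xi$ is ample on $S$, then $\xi$ is ample on $M$.
\end{lm}
\begin{proof}
We may work over a connected component of $\Mcal$, where $\pi$ has constant degree $e$. Choose $t>0$ such that $\pi^*(\xi-tH)$ is ample. Then a positive multiple of $\xi-tH$ is represented by a line bundle $L$ with $\pi^*L$ globally generated.

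Given a closed point $x$ of $M$, a general section of $\pi^*L$ vanishes at none of the finitely many points above $x$. Since $\pi$ is finite and flat, this section has a norm. The norm is a section of $L^e$ that does not vanish at $x$. Thus $\xi-tH$ is semiample on $M$, and $\xi$ is ample.
\end{proof}

\subsection{Ampleness of $\lambda_1$}\leavevmode

\begin{thm}\label{thm:main}
The classes $\lambda_1=\det f_*\omega$ and $\mu=\det Rf_*\omega$ are ample on $M$. So is $x\mu-\lambda_2$, for every rational $x>51$.
\end{thm}
\begin{proof}
By Lemma \ref{lm:descent} it is enough to prove that these classes are ample on $S$. We replace $S$ by one of its connected components. Then $d:=f_*\delta$ belongs to $\Gr^0(S)=\QQ$.

By Lemma \ref{lm:total}, we can apply Theorem \ref{thm:discriminant} to $A=k+\epsilon f^*H$ and to the ample class $\epsilon H$. We find that
\[ f_*(\delta A)+\epsilon H=\beta+\epsilon(d+1)H \]
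is semiample for every $\epsilon>0$. Given $t>0$, choose $\epsilon$ with $\epsilon(d+1)<t$. It follows that
\begin{equation}\label{eq:beta}
\beta+tH\ \text{ is ample for every rational }t>0.
\end{equation}

Recall that $H=\lambda_\nu$ on $S$. So relation (\ref{eq:key}) reads
\[ (96a_\nu+2\nu-1)\,\mu=a_\nu\big(\beta+a_\nu^{-1}H\big), \]
and $\mu$ is ample by (\ref{eq:beta}). By Lemma \ref{lm:alpha}, the class $\lambda_1=\mu+\alpha$ is ample on $S_{\rm red}$, hence on $S$.

Finally, Proposition \ref{prop:relations} gives
\[ x\mu-\lambda_2=\tfrac12(\beta+tH)+\big((x-51)\mu-\tfrac t2H\big). \]
Both summands are ample for small $t>0$.
\end{proof}

\subsection{Surfaces with constant periods and complete families}\leavevmode

\begin{cor}\label{cor:pg0}
The open and closed subscheme $M_0\subset M$ of surfaces with $p_g=0$ is quasi-affine. In particular it contains no complete curve. Moreover, let $Y\subset\overline M$ be an irreducible closed subvariety of positive dimension that meets $M_0$. Then $Y\smallsetminus M_0$ has a component of codimension one in $Y$.
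\end{cor}
\begin{proof}
Over $M_0$ we have $f_*\omega=0$, so $\lambda_1$ is trivial. By Theorem \ref{thm:main}, the structure sheaf of $M_0$ is ample.

It follows that $Y\cap M_0$ carries a nonconstant regular function. If the complement of $Y\cap M_0$ had no component of codimension one, this function would extend to the normalization of $Y$. That is impossible, as $Y$ is projective.
\end{proof}

\begin{cor}\label{cor:periods}
Let $B$ be a smooth connected variety, and let $p:Y\to B$ be a smooth projective family of minimal surfaces of general type. Assume that the Hodge structure on $R^2p_*\ZZ$ is locally constant, and that the moduli map $B\to M$ is quasi-finite. Then $B$ is quasi-affine.
\end{cor}
\begin{proof}
The moduli map is given by the relative canonical model $f:X\to B$, and $f_*\omega=p_*\omega_{Y/B}$. The class $\lambda_1$ is ample on $B$ by Theorem \ref{thm:main}.

The monodromy of $R^2p_*\QQ$ preserves a lattice and the Hodge metric, so it is finite. The Gauss--Manin connection has regular singularities. It therefore becomes algebraically trivial on a finite \'etale cover of $B$, and so does its flat subbundle $p_*\omega_{Y/B}$. Taking norms, we see that $\lambda_1$ is torsion in $\Pic(B)$. Hence $\Ocal_B$ is ample.
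\end{proof}

\begin{cor}\label{cor:slope}
Let $f:X\to B$ be a family of canonical surfaces over a smooth connected projective curve. Then
\[ K_{X/B}^3\leq96\,(\deg f_*\omega-\deg R^1f_*\omega). \]
If the family is not isotrivial, then $\deg f_*\omega>\deg R^1f_*\omega\geq0$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} we have $\deg\lambda_2\leq51\deg\mu$. By Proposition \ref{prop:relations}, this means that $\deg\kappa\leq96\deg\mu$. Moreover $\deg\kappa=K_{X/B}^3$, since both are six times the coefficient of $\nu^3$ in $\deg\lambda_\nu$. The last assertion follows from the ampleness of $\mu$ and from Lemma \ref{lm:alpha}.
\end{proof}

\begin{rmk}
Let $p:Y\to B$ be a non-isotrivial smooth family of curves over a projective curve, and set $\ell:=\deg p_*\omega_{Y/B}>0$. Let $T$ be a curve of genus $h\geq2$. For the family $X=Y\times T\to B$ we have
\[ \deg\mu=(h-1)\ell,\qquad K_{X/B}^3=3(2h-2)K_{Y/B}^2=72(h-1)\ell. \]
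So the best constant in Corollary \ref{cor:slope} lies between $72$ and $96$. We have not determined it.
\end{rmk}

\end{document}
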